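\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\go}{\omega}
\newcommand{\gs}{\sigma}
\newcommand{\gep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Critical Ising model with a disordered wall]{Critical Ising model with site disorder on the wall: Disorder is marginally irrelevant}
\author{Claude}
\date{Autonomous unpublished manuscript}

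\begin{abstract}
We consider the critical planar Ising model with i.i.d.\ bounded symmetric magnetic fields on the boundary. As for the marginal pinning models, the Harris criterion is inconclusive, because a site of the wall is felt at distance $n$ with strength $n^{-1/2}$. Cardy predicted that weak disorder is irrelevant. We prove that it is irrelevant at every strength: at macroscopic distance from the wall, the quenched measure approaches in total variation the measure with free boundary condition. This covers i.i.d.\ $\pm$ boundary conditions. We also show that the marginal series of boundary correlations, which diverges logarithmically in the pure model, converges in the presence of disorder. The proof combines scale-dependent tilts of the environment with a boundary inequality for the fermionic observable that holds for fields of arbitrary signs.
\end{abstract}

\maketitle

\section{The model and the results}

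\subsection{Background and motivations}

Consider a critical system whose wall carries an i.i.d.\ potential, and suppose that the quantity coupled to this potential is felt at distance $n$ with strength $u(n)$. The Harris criterion \cite{Ha,DHV} says that weak disorder is irrelevant when $\sum u(n)^2$ converges, and relevant when this sum diverges like a power. It says nothing in the marginal case $u(n)\asymp n^{-1/2}$.

Lacoin \cite{L} decided the marginal case for a hierarchical pinning model with site disorder, by shifting the environment at each scale by an amount adapted to the Green function. Disorder turned out to be relevant. The same conclusion was then reached for pinning of the random walk \cite{GLT}, with sharp asymptotics in \cite{BL}. It also holds for the two-dimensional directed polymer (see \cite{BN} for sharp bounds).

The renormalization group picture allows the opposite outcome, in which the effective disorder slowly decays to zero. The classical candidates come from the critical planar Ising model. For bond disorder in the bulk, the recent preprint \cite{OA} obtains quenched convergence to $\mathrm{SLE}_3$ when the disorder is two-valued and sufficiently weak. The direct counterpart of the pinning problem is the model with a random magnetic field on the wall, where again $u(n)\asymp n^{-1/2}$. Cardy \cite{Ca} predicted that a weak field of this kind is marginally irrelevant and produces only logarithmic corrections to the free boundary behavior. Simulations support this \cite{PBTI}, but we know of no proof, even for weak disorder. Rigorous work has concerned random boundary conditions at low temperature \cite{ENS} and random fields in the bulk, which are relevant (see \cite{DHX} for the critical temperature).

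Here we prove marginal irrelevance for this model, with no smallness assumption on the disorder.

\subsection{The model}

Throughout, $\beta=\frac12\log(1+\sqrt2)$, so that $\sinh2\beta=1$ and $\cosh2\beta=\sqrt2$. For a finite subgraph $G$ of $\Z^2$ and a field $h\in\R^G$, set
\begin{equation}
\mu_{G,h}(\gs)=\frac1{Z_{G,h}}\exp\Big(\beta\sum_{xy\in E(G)}\gs_x\gs_y+\sum_{x\in G}h_x\gs_x\Big),\qquad\gs\in\{-1,1\}^G .
\end{equation}
The expectation is $\la\cdot\ra_{G,h}$, and $h=0$ gives the free boundary condition. The environment $\go$, with law $\bbP$, consists of i.i.d.\ \emph{symmetric} variables such that $|\go_x|\le b$ and $\bbE[\go_x^2]>0$. The number $b<\infty$ is arbitrary. Constants $c,C$ may depend on the law of $\go_x$, and distances are in the supremum norm.

We use two geometries. The first is the square $\Lambda_N=\{0,\dots,N\}^2$, with fields on its boundary. We write $d_{N,\gep}(h,h')$ for the total variation distance between $\mu_{\Lambda_N,h}$ and $\mu_{\Lambda_N,h'}$, restricted to the spins at distance at least $\gep N$ from the boundary.

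The second is the half-plane $\bbH=\Z\times\Z_{\ge0}$, with fields on the wall $\Z\times\{0\}$, which we identify with $\Z$. Let $B_n=[-n,n]\times[0,n]$ and let $\partial B_n$ be the union of its top and lateral sides. The \emph{response} at distance $n$ is
\begin{equation}
I_n(h)=\la\gs_0\mid\gs\equiv+\text{ on }\partial B_n\ra_{B_n,h}-\la\gs_0\mid\gs\equiv-\text{ on }\partial B_n\ra_{B_n,h}.
\end{equation}
By the FKG inequality, this is the oscillation of $\la\gs_0\mid\gs_{\partial B_n}\ra_{B_n,h}$. The same quantity centered at the site $i$ is denoted by $I^i_n(h)$.

\begin{rem}\rm
The response plays the role of the Green function in \cite{L}. In the pure model $I_n(0)\asymp n^{-1/2}$ \cite{DHN}, which is the marginal decay.
\end{rem}

\subsection{Some mixing estimates}

For disjoint $A,A'\subset G$, contract $A$ and $A'$ to one vertex each, and let $\tanh J(A,A')$ be the correlation of the two resulting spins in zero field. It increases with $G$, and it is a connection probability for the critical FK-Ising model. The crossing estimates and the half-plane one-arm estimate of \cite{DHN}, combined by the usual gluing argument, give
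\begin{align}
J(A,A')&\le C_\gep&&\text{if }\operatorname{dist}(A,A')\ge\gep\operatorname{diam}A,\label{eq:Ja}\\
J(A,A')&\le C\sqrt{r/n}&&\text{if }G\subset\bbH,\ A\subset B_r,\ A'\cap B_{n-1}=\emptyset,\ 2\le2r\le n.\label{eq:Jb}
\end{align}
We also use translations and rotations of \eqref{eq:Jb}.

To pass to arbitrary fields we rely on the inequality of Ding, Song and Sun \cite{DSS}: for a ferromagnetic Ising model on any finite graph and any external field, $\Cov(\gs_x,\gs_y)$ is at most its value in zero field.

\begin{lemma}\label{lem:mix}
Let $J=J(A,A')$. For every field $h$ and all nonzero functions $f(\gs_A)\ge0$ and $f'(\gs_{A'})\ge0$,
\begin{equation}
e^{-8J}\le\frac{\la ff'\ra_{G,h}}{\la f\ra_{G,h}\la f'\ra_{G,h}}\le e^{8J}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(\tau,\xi)=\log\mu_{G,h}(\gs_A=\tau,\gs_{A'}=\xi)$. Marginals inherit the FKG lattice condition \cite{KR}, so
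\[
K(\tau,\xi)=\phi(\tau,\xi)-\phi(\tau,-)-\phi(-,\xi)+\phi(-,-)
\]
is nondecreasing in both variables, and $0\le K\le K(+,+)$. Contract $A$ and $A'$, and adjust the fields at the two new spins $s,s'$ so that their law is proportional to $\exp(K(+,+)ss'/4)$. Their covariance is then $\tanh(K(+,+)/4)$, and \cite{DSS} gives $K(+,+)\le4J$. Hence the law of $(\gs_A,\gs_{A'})$ is a product measure multiplied by a function with values in $[1,e^{4J}]$, which implies the claim.
\end{proof}

In particular, changing the fields on $A$ multiplies the law of $\gs_{A'}$ by a density in $[e^{-8J},e^{8J}]$, and
\begin{equation}\label{eq:osc}
\osc\la f(\gs_A)\mid\gs_{A'}\ra_{G,h}\le C\,J(A,A')\osc f .
\end{equation}
With \eqref{eq:Jb}, this shows that the model on $\bbH$ has a unique Gibbs measure for every field on the wall.

\subsection{Main results: irrelevance at every strength}

Our main result says that a disordered wall is asymptotically a free wall.

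\begin{theorem}\label{th:main}
Let $\Sigma$ be a union of sides of $\Lambda_N$, and let $h_N$ be any deterministic field on the rest of the boundary. For every $\gep>0$,
\begin{equation}
\lim_{N\to\infty}\bbE\big[d_{N,\gep}(h_N+\go\ind_\Sigma,\,h_N)\big]=0 .
\end{equation}
In particular, with disorder on the whole boundary, $d_{N,\gep}(\go,0)\to0$ in probability.
\end{theorem}

\begin{rem}\rm
The choice $\go_x=\pm\beta$ corresponds to freezing the spins outside $\Lambda_N$ according to fair coin tosses. The fields at the four corners then have another law, but they play no role in the proof.

The theorem also identifies the quenched correlations. Given the spins on the boundaries of disjoint macroscopic boxes around $k$ distinct interior points, the expected product of the $k$ spins is $O(N^{-k/8})$. So the $k$-point functions with and without disorder differ by $o(N^{-k/8})$ in $\mathbb L^1(\bbP)$. Both therefore have the conformally covariant limit of \cite{CHI} for the free boundary condition.
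\end{rem}

Disorder does leave a trace on the wall itself. Let $\overline C(r)=\bbE[\Cov_{\bbH,\go}(\gs_0,\gs_r)]$. In the pure model this covariance is of order $1/r$ \cite{MW}, so the series below diverges logarithmically.

\begin{theorem}\label{th:sum}
We have $0\le\overline C(r)\le C/(r\log\log r)$ for $r\ge3$, and
\begin{equation}\label{eq:sum}
\sum_{r\ge1}r\,\overline C(r)^2<\infty .
\end{equation}
\end{theorem}

\begin{rem}\rm
The renormalization group heuristic suggests $\overline C(r)\asymp1/(r\log r)$. We do not prove this, we give no lower bound on $\overline C$, and Theorem \ref{th:main} comes without a rate. What \eqref{eq:sum} gives is a correction by a power of the logarithm at most distances: $\overline C(r)\le r^{-1}(\log r)^{-1/2}$ outside a set of $r$ over which $\sum1/(r\log r)$ converges.
\end{rem}

The proof has two parts of different nature. In Section \ref{sec:tilt} we show that $I_n(\go)=o(n^{-1/2})$ in mean, so that the system forgets the realization of $\go$. This does not tell us which boundary condition appears in the limit, since disorder could generate a deterministic effect, as it does when it shifts the critical point of a pinning model.

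Section \ref{sec:flip} provides the missing tool. It extends Smirnov's primitive of the squared fermionic observable \cite{Sm,CS,Iz} to walls with fields of arbitrary signs, and it already yields \eqref{eq:sum}. In Section \ref{sec:free} we use it to identify the limit.

\section{The decay of the response: tilting the environment}\label{sec:tilt}

Set $\rho_n=\sqrt n\,I_n$. This section is devoted to the following estimate.

\begin{proposition}\label{prop:resp}
We have $\rho_n(h)\le C$ for every field $h$, and $\bbE[\rho_n(\go)]\le C/\sqrt{\log\log n}$ for $n\ge3$.
\end{proposition}

The idea that a bounded free energy difference forces a small response after a shift of the field goes back to Aizenman and Wehr \cite{AW}. Our quantitative use of it is close to Chatterjee's \cite{Ch}. As in \cite{L}, the size of the tilt depends on the scale, so that all scales have the same cost.

\subsection{Two preliminary bounds}

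Apply \eqref{eq:osc} and \eqref{eq:Jb} to $f=\la\gs_0\mid\gs_{\partial B_r}\ra$. This gives $I_n\le C\sqrt{r/n}\,I_r$ for $r\le n/2$. Since $I_n$ is nonincreasing in $n$, we get
\begin{equation}\label{eq:mono}
\rho_n(h)\le C\rho_r(h),\qquad1\le r\le n .
\end{equation}
The case $r=1$ is the first claim of the proposition.

We will also use the following fact.
\begin{itemize}
\item[$(*)$] Moving $h_i$ within $[-b,b]$ changes $\Cov(\gs_i,\gs_j)$ by a bounded factor. The same holds for the difference of the expectations of $\gs_i$ under two boundary conditions.
\end{itemize}
Indeed, the first quantity is $4(p_{++}p_{--}-p_{+-}p_{-+})$, where $p$ is the law of $(\gs_i,\gs_j)$. The second has the form $\tanh(h_i+\lambda)-\tanh(h_i+\lambda')$.

\subsection{Tilting at one scale}

Let $\bbP_{\theta,A}$ be the law whose density with respect to $\bbP$ is proportional to $\exp(\theta\sum_{i\in A}\go_i)$.

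\begin{lemma}\label{lem:one}
If $1\le K\le\sqrt n$, there exist $\theta\in[0,K/\sqrt n]$ and an interval $A$ of $2n+1$ sites such that $\bbE_{\theta,A}[\rho_{3n}]\le C/K$.
\end{lemma}

\begin{proof}
Take first $A=[-n,n]$ and set
\[
D(h)=\log\frac{\mu_{B_{2n},h}(\gs\equiv+\text{ on }\partial B_{2n})}{\mu_{B_{2n},h}(\gs\equiv-\text{ on }\partial B_{2n})}.
\]
By Lemma \ref{lem:mix} and \eqref{eq:Ja}, the oscillation of $D$ in the variables $(h_i)_{i\in A}$ is bounded by a constant. For $i\in A$, the derivative $\partial D/\partial h_i$ is the difference of the expectations of $\gs_i$ under the $+$ and $-$ boundary conditions. It is at least $I^i_{3n}(h)$, because $B_{2n}\subset i+B_{3n}$. By $(*)$, for $\theta\le1$,
\[
\frac{d}{d\theta}\bbE_{\theta,A}[D]=\sum_{i\in A}\Cov_{\theta,A}(\go_i,D)\ge c\sum_{i\in A}\bbE_{\theta,A}[I^i_{3n}] .
\]
Integrating over $[0,K/\sqrt n]$, we find $\theta$ and $i$ such that $\bbE_{\theta,A}[I^i_{3n}]\le C/(K\sqrt n)$. It remains to translate by $-i$.
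\end{proof}

\subsection{Proof of Proposition \ref{prop:resp}}

We may assume that $n$ is large. Let $m$ be the largest integer with $3\cdot4^{2m}\le n$, and let $1\le K\le2^m$. For $m<k\le2m$, let $L_k$ be the density of the law given by Lemma \ref{lem:one} at scale $4^k$, with parameters $\theta_k$ and $A_k$.

The logarithmic moment generating function of $\go_0$ has second derivative at most $b^2$. Hence
\[
\bbE[L_jL_k]\le\exp\big(b^2\theta_j\theta_k|A_j\cap A_k|\big)\le\exp\big(3b^2K^22^{-|j-k|}\big),
\]
and $L=\frac1m\sum_kL_k$ has variance at most $Ce^{3b^2K^2}/m$. By \eqref{eq:mono}, $\bbE[L_k\rho_n]\le C/K$ for each $k$. Since $\rho_n\le C$,
\[
\bbE[\rho_n]\le\bbE[L\rho_n]+C\sqrt{\Var L}\le\frac CK+\frac{Ce^{3b^2K^2/2}}{\sqrt m}.
\]
The choice $K=c\sqrt{\log m}$ with $c$ small concludes the proof. \qed

\medskip

The first claim of Theorem \ref{th:sum} follows. Take $n=\lfloor r/3\rfloor$ and condition on the spins on $\partial B_n$ and on $r+\partial B_n$. This gives $0\le\Cov(\gs_0,\gs_r)\le I^0_n(\go)I^r_n(\go)$, and the two factors are independent.

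\section{Flipping the disorder: a boundary inequality}\label{sec:flip}

Let $\Gamma=\{0,\dots,N\}\times\{0,\dots,M\}$ and let $T$ be its top row. In this section $h$ is a deterministic field with $|h_i|\le b$, supported on the sites $1,\dots,N-1$ of the bottom row. We drop the index $\Gamma$, and we write $h^{(i)}$ for the field obtained by reversing the signs of $h_1,\dots,h_i$. The next bound holds for every such $h$.

\begin{proposition}\label{prop:flip}
If $N=M=10\ell$ and $h$ is supported in $S=\{6\ell+1,\dots,7\ell\}$, then
\begin{equation}
\sum_{i\in S}\big(Z_{h^{(i)}}/Z_h\big)^2\le C\ell .
\end{equation}
\end{proposition}

\subsection{The observable}

Add a ghost vertex $g$ below $\Gamma$, and join it to each site $i\in\{1,\dots,N-1\}$ by an edge with coupling $h_i$. The new graph is planar. For even observables, its zero-field Ising model coincides with $\mu_h$ under the convention $\gs_g=1$. Its faces are the unit squares, the triangles $t_i$ with vertices $g,i,i+1$ for $1\le i\le N-2$, and the outer face $t_0=t_{N-1}$. Write $\beta_{xy}$ for the coupling of the edge $xy$.

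Fix a source $w\in T\cup\{g\}$. For a dual path $\gamma$ that starts at $t_0$ and crosses each edge at most once, define the order-disorder correlation \cite{KC}
\begin{equation}
X_\gamma(v)=\Big\la\gs_v\gs_w\prod_{xy\text{ crossed by }\gamma}e^{-2\beta_{xy}\gs_x\gs_y}\Big\ra .
\end{equation}
Two paths with the same endpoint differ by a cut. Flipping the spins on one side of it shows that $X_\gamma(v)$ changes sign if the cut separates $v$ from $w$, and is unchanged otherwise.

If $\gamma'$ extends $\gamma$ across the edge $vv'$, then
\begin{equation}\label{eq:prop}
X_{\gamma'}(v)=\cosh(2\beta_{vv'})X_\gamma(v)-\sinh(2\beta_{vv'})X_\gamma(v'),
\end{equation}
and likewise with $v$ and $v'$ exchanged. So $X_\gamma(v)^2-X_\gamma(v')^2$ is unchanged by the extension, whatever the sign of $\beta_{vv'}$. There is therefore a unique function $H$ on vertices and faces such that $H(g)=0$ and
\begin{equation}\label{eq:H}
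H(v)-H(u)=X_\gamma(v)^2\qquad\text{if $\gamma$ ends at a face $u$ adjacent to $v$}.
\end{equation}
The path that crosses the first $i$ ghost edges gives
\begin{equation}\label{eq:a}
H(t_i)=-a_i^2,\qquad a_i:=\frac{Z_{h^{(i)}}}{Z_h}\la\gs_w\ra_{h^{(i)}} .
\end{equation}

\subsection{Local inequalities}

For a boundary vertex $v$ of $\Gamma$, set $t(v)=t_i$ if $v$ is the bottom site $i\in\{1,\dots,N-1\}$, and $t(v)=t_0$ otherwise. The symbol $\sim$ denotes adjacency in $\Gamma$, and $\nu=2\sqrt2-2$. Parts (i) and (ii) below are classical \cite{Sm,CS,Iz}. Part (iii) is the one that handles the disorder.

\begin{lemma}\label{lem:loc}
{\rm(i)} $H$ is subharmonic at the interior vertices of $\Gamma$. As a function on faces, it is superharmonic at the unit squares.

{\rm(ii)} At a boundary vertex $v\ne w$ with $h_v=0$,
\[
\sum_{v'\sim v}\big(H(v')-H(v)\big)\ge\nu\big(H(v)-H(t(v))\big).
\]

{\rm(iii)} There is $\kappa=\kappa(b)\in(0,1)$ such that, at every boundary vertex $v\ne w$,
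\[
H(v)\le(1-\kappa)\max_{v'\sim v}H(v')_++\kappa H(t(v)).
\]
\end{lemma}

\begin{proof}
Start from a path that ends next to $v$ and avoids the edges at $v$. Extend it around $v$, across the lattice edges $vv_1,\dots,vv_d$. For the bottom site $i$ we go from $t_{i-1}$ to $t_i$. Let $x_0,\dots,x_d$ be the successive values of $X(v)$. By \eqref{eq:prop} and \eqref{eq:H},
\begin{equation}\label{eq:inc}
H(v_j)-H(v)=x_{j-1}^2+x_j^2-2\sqrt2\,x_{j-1}x_j .
\end{equation}
A full turn around $v\neq w$ changes the sign of $X(v)$.

At an interior vertex $x_4=-x_0$, and the four terms \eqref{eq:inc} add up to
\[
(\sqrt2x_1-x_0-x_2)^2+(\sqrt2x_3-x_2+x_0)^2\ge0 .
\]
The statement for faces is the dual computation \cite[Section 3.3]{CS}.

At a boundary vertex with no field, $x_d=-x_0$ and $x_0^2=H(v)-H(t(v))$. If $d=3$, the last display shows that the three terms \eqref{eq:inc} add up to at least $\nu x_0^2$. If $d=2$ they add up to $2x_0^2+2x_1^2$. This proves (ii).

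For (iii), let $a$ be the value of $X(g)$ when the path reaches $t(v)$. Completing the turn across the ghost edge, if there is one, gives
\[
-x_0=x_d\cosh2h_v-a\sinh2h_v,\qquad H(v)=x_d^2-a^2,\qquad H(t(v))=-a^2 .
\]
Set $P=\max_jH(v_j)_+$. Then $P-H(v)$ is a continuous function of $(x_1,\dots,x_d,a)$ and $h_v$, homogeneous of degree two in the first group of variables. We claim that it is positive unless that group vanishes.

Suppose that $P\le H(v)$. Then every term \eqref{eq:inc} is nonpositive, so consecutive $x_j$ either have the same sign or both vanish. Thus $x_0x_d>0$ unless all the $x_j$ vanish. On the other hand $H(v)\ge0$ means $|a|\le|x_d|$, which forces $x_0x_d\le0$. So all the $x_j$ vanish, and then so does $a$.

By compactness of the unit sphere and of $[-b,b]$, we get $P-H(v)\ge\kappa(P+a^2)$ for some $\kappa>0$. This is (iii).
\end{proof}

We will combine (i) and (ii) with the following \emph{killed walk}. It is the simple random walk on $\Gamma$, except that at a boundary vertex $v$ of degree $d$ it is killed with probability $\nu/(d+\nu)$, and $H$ is then given the value $H(t(v))$. Along this walk $H$ is a submartingale until the first visit to $w$ or to a site with nonzero field.

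Write $d(z)$ for the distance from $z$ to the boundary of $\Gamma$. The number of visits to the boundary has a geometric tail, so gambler's ruin gives
\begin{equation}\label{eq:walk}
\mathbf P_z(\text{the walk travels a distance $R$ before it is killed})\le C\,\frac{d(z)+1}R .
\end{equation}

\subsection{A gap controls its neighborhood}

The numbers $a_i$ are constant on an interval where $h=0$. The next lemma says that their value on such a gap controls their mean square nearby.

\begin{lemma}\label{lem:gap}
Let $x$ be a bottom site and $1\le\ell\le n/4$. Assume that $x+B_n$ is contained in $\Gamma$ and meets neither its top nor its lateral sides, and that $h=0$ on $[x-\ell,x+\ell]$. Assume also that $H(z)\le\delta(z_2+1)$ for all $z=(z_1,z_2)\in x+B_n$, where $\delta\ge0$. Then
\begin{equation}
\sum_{|i-x|\le n/2}a_i^2\le Cn^2\Big(\frac{a_x^2}\ell+\delta\Big).
\end{equation}
\end{lemma}

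\begin{proof}
Run the killed walk from $x$. Stop it when it reaches $x+\partial B_n$ or a bottom site outside the gap. By \eqref{eq:walk}, it is stopped before being killed with probability $p\le C/\ell$, and it is stopped on $x+\partial B_n$ with probability $p'\le C/n$.

For $\ell<|i-x|\le n/2$, it is stopped at $i$ with probability $p_i\ge c/n^2$. To see this, let it step upward first and use the Poisson kernel of the box.

At a stopping site $i$ not in $x+\partial B_n$, Lemma \ref{lem:loc}(iii) gives $H(i)\le2\delta-\kappa a_i^2$. Also $H(x)\ge H(t_x)=-a_x^2$ by \eqref{eq:H}. Optional stopping yields
\[
-a_x^2\le-(1-p)a_x^2+2\delta+p'\delta(n+1)-\kappa\sum_{\ell<|i-x|\le n/2}p_ia_i^2 .
\]
This bounds the sum over the sites outside the gap. The gap itself contributes $(2\ell+1)a_x^2\le Cn^2a_x^2/\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flip} and of \eqref{eq:sum}}

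Take $w=g$, so that $a_i=Z_{h^{(i)}}/Z_h$. By Lemma \ref{lem:loc}(i) the maximum of $H$ over $\Gamma$ is attained on the boundary, and by (iii) it cannot be positive. Lemma \ref{lem:gap} with $x=5\ell$, $n=4\ell$, $\delta=0$ and $a_x=1$ now gives the proposition.

To prove \eqref{eq:sum}, take $h=\go\ind_S$ and set $F_k=\log(Z_{h^{(k)}}/Z_h)$. The map $h\mapsto h^{(k)}$ preserves the law of $h$ and changes the sign of $F_k$. Therefore $\bbE[e^{2F_k}]=\bbE[\cosh2F_k]\ge2\bbE[F_k^2]$, and the proposition gives $\sum_{k\in S}\bbE[F_k^2]\le C\ell$.

For $i\le k<j$ in $S$, the same symmetry gives $\bbE[\go_i\go_jF_k]=-2\bbE[\go_i\go_j\log Z_h]$. We have $\partial_i\partial_j\log Z_h=\Cov_h(\gs_i,\gs_j)\ge0$. Averaging over the signs of $\go_i$ and $\go_j$ and using $(*)$, we get
\[
\bbE[\go_i\go_j\log Z_h]\ge c\,\bbE[\Cov_h(\gs_i,\gs_j)] .
\]
The variables $\go_i\go_j$, $i<j$, are orthogonal. Bessel's inequality for each $F_k$, summed over $k$, yields
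\[
\frac1\ell\sum_{i<j\text{ in }S}(j-i)\,\bbE[\Cov_h(\gs_i,\gs_j)]^2\le C .
\]
Fix $r$. By Lemma \ref{lem:mix} and \eqref{eq:Jb}, $\bbE[\Cov_h(\gs_i,\gs_{i+r})]\to\overline C(r)$ as $\ell\to\infty$, uniformly over the $i\in S$ at distance at least $\sqrt\ell$ from the ends of $S$. Fatou's lemma gives \eqref{eq:sum}. \qed

\section{The limit is free: opening gaps in the wall}\label{sec:free}

Fix $\alpha\in(0,1/4)$, on which constants may now depend. Let $M=\lfloor\alpha N/3\rfloor$ and $S=[\alpha N,(1-\alpha)N]\cap\Z$. We keep the notation of Section \ref{sec:flip}. Let $\Gamma'=\{0,\dots,N\}\times\{0,\dots,2M+1\}$ and let $\pi_h$ be the law of row $M+1$ under $\mu_{\Gamma',h}$. Theorem \ref{th:main} will follow from the case of one disordered side.

\begin{proposition}\label{prop:slab}
$\bbE\,\|\pi_{\go\ind_S}-\pi_0\|_{TV}\to0$ as $N\to\infty$.
\end{proposition}

\subsection{Reduction to two-point functions}

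\begin{lemma}\label{lem:pf}
With expectations taken in $\Gamma$,
\begin{equation}
\|\pi_h-\pi_0\|_{TV}^2\le\sum_{x,w\in T}\big(\la\gs_x\gs_w\ra_h-\la\gs_x\gs_w\ra_0\big)^2+\sum_{w\in T}\la\gs_w\ra_h^2 .
\end{equation}
\end{lemma}

\begin{proof}
Insert a spin $\tau_x$ in the middle of each edge between rows $M$ and $M+1$. Give the two half-edges the coupling whose hyperbolic tangent is $q=\sqrt{\tanh\beta}$. This does not change the law of the other spins.

Let $P_h$ be the law of $\tau$ when the upper half of $\Gamma'$ is removed. Its Fourier--Walsh coefficients are $q^{|A|}\la\prod_{x\in A}\gs_x\ra_h$ for $A\subset T$. In the full graph, the law of $\tau$ is proportional to $P_hP_0$, and the law of the upper half given $\tau$ does not depend on $h$. With $p_h=P_h/\|P_h\|_2$, the Cauchy--Schwarz inequality gives $\|\pi_h-\pi_0\|_{TV}\le\|p_h-p_0\|_2$.

The vertices of $T\cup\{g\}$ lie on the outer face, so their correlations are Pfaffians of two-point functions \cite{GBK}. This is an algebraic identity, valid for couplings of either sign. The vector of Fourier--Walsh coefficients is thus
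\[
V(Q_h)=\big(\Pf\,(Q_h)_A\big)_{A\subset T\cup\{g\},\ |A|\text{ even}} .
\]
Here $Q_h$ is antisymmetric, with entries $q^2\la\gs_x\gs_w\ra_h$ and $q\la\gs_w\ra_h$ above the diagonal.

The minor summation formula \cite{St} reads $V(Q)\cdot V(Q')=\det(1+Q^{\top}Q')^{1/2}$. Along a path $Q_s$, the squared speed of $V/\|V\|_2$ is therefore
\begin{align*}
\partial_s\partial_{s'}\log\big(V(Q_s)\cdot V(Q_{s'})\big)\big|_{s'=s}
&=\tfrac12\operatorname{tr}\big[(1+Q^{\top}Q)^{-1}\dot Q^{\top}(1+QQ^{\top})^{-1}\dot Q\big]\\
&\le\tfrac12\operatorname{tr}[\dot Q^{\top}\dot Q].
\end{align*}
Apply this to the segment from $Q_0$ to $Q_h$ and use Parseval's identity.
\end{proof}

\subsection{A deterministic criterion}

From now on the source $w$ is in $T$.

\begin{lemma}\label{lem:up}
For $s>0$ and every vertex $z$ with $|z-w|\ge sN$, we have $H(z)\le C_s(d(z)+1)/N^2$.
\end{lemma}

\begin{proof}
Let $k$ be a large constant. Let $U$ be the Dirichlet Green function, with pole $w$, of the rectangle obtained by enlarging $\Gamma$ by $k$ in all four directions. By the discrete Harnack inequality, $U(v')\le(1+C/k)U(v)$ if $v'\sim v$ and $|v-w|>k$. Choose $k$ so that $(1-\kappa)(1+C/k)<1$.

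If the maximum of $H/U$ over $\Gamma$ is positive, Lemma \ref{lem:loc}(i) shows that it is attained on the boundary. By (iii), it is attained within distance $k$ of $w$. There $U\ge c$, and $H\le C$ because $H(t_0)\le0$ and $|X_\gamma|$ is bounded for short paths $\gamma$. So $H\le CU$ on $\Gamma$, and the claim follows from gambler's ruin estimates for $U$.
\end{proof}

We need the regularity theory of Chelkak and Smirnov, which we now recall. In the interior of $\Gamma$, solutions $X$ of \eqref{eq:prop} correspond linearly to s-holomorphic functions $F$. The values of $X$ are, up to sign, projections of $F$ on fixed lines, and $H$ is the discrete primitive $\operatorname{Im}\int F^2$ (see \cite[Section 3]{CS} and \cite{CCK}). By \cite[Theorem 3.12]{CS}:
\begin{itemize}
\item[(R1)] At the center of a box of radius $R$ in the interior of $\Gamma$, $X^2\le CR^{-1}\osc H$, where the oscillation is taken over the box.
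\item[(R2)] Rescale the lattice by $1/N$. If $NH$ is bounded on compact subsets of a domain, then along a subsequence $NF$ converges locally uniformly to a holomorphic function $f$, and $NH$ converges to $\operatorname{Im}\int f^2$.
\end{itemize}

Define
\begin{equation}
\mm=Na_0^2+\sum_{i=1}^{N-2}a_i^2,\qquad\Delta=N\max_{x\in T}\big|\la\gs_x\gs_w\ra_h-\la\gs_x\gs_w\ra_0\big| .
\end{equation}

\begin{lemma}\label{lem:crit}
Uniformly in $w\in T$ and in fields bounded by $b$:
\begin{itemize}
\item[(i)] $\Delta$ is bounded when $\mm$ is bounded;
\item[(ii)] $\Delta\to0$ when $N\to\infty$ and $\mm\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $\mm\le K$, and let constants depend on $K$.

\smallskip\noindent\emph{Step 1: a bound on the middle row.}
The function $H^*=H+a_0^2$ vanishes at $t_0$ and is at least $-a_i^2$ at $t_i$. It is superharmonic on faces, so the Poisson kernel bound gives
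\begin{equation}\label{eq:low}
H^*(z)\ge-C_s\,\mm\,(d(z)+1)/N^2
\end{equation}
for faces at height at least $sN$. By \eqref{eq:H} the same bound holds for vertices.

By Lemma \ref{lem:up}, $H^*\le C/N$ at heights between $M/8$ and $7M/8$. The killed walk and \eqref{eq:walk} improve this to $H^*(z)\le C(d(z)+1)/N^2$ at heights between $M/4$ and $3M/4$. So $|H^*(z)|\le C(d(z)+1)/N^2$ in the latter band, for vertices and for faces.

It follows that $|X|\le C/N$ along the middle row $\lfloor M/2\rfloor$, up to the lateral sides. Use (R1) with $R$ of order $d(z)$ when $d(z)$ is large, and \eqref{eq:H} when it is bounded. All of this also applies to the observable $X^0$ of the zero field, for which $\mm=0$.

\smallskip\noindent\emph{Step 2: the difference has no source.}
Set $\widetilde X_\gamma=X_\gamma-X_\gamma^0$, for paths $\gamma$ that cross neither ghost edges nor edges of the bottom row. For these paths $X$ and $X^0$ obey the same sign rule and the same equations \eqref{eq:prop}. So \eqref{eq:H} defines a function $\widetilde H$, which we normalize by $\widetilde H(t_0)=0$. For $x\in T$,
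\[
\widetilde H(x)=\big(\la\gs_x\gs_w\ra_h-\la\gs_x\gs_w\ra_0\big)^2 .
\]
The function $\widetilde H$ satisfies (i) and (ii) of Lemma \ref{lem:loc} above the middle row. This includes the vertex $w$. Indeed, $X(w)=X^0(w)=1$ both before and after the turn around $w$, so for the difference we have $x_0=x_d=0$.

Let $\widetilde m$ be the maximum of $|\widetilde H|$ on the middle row. The killed walk and \eqref{eq:walk} give
\begin{equation}\label{eq:tilde}
\widetilde H\le\widetilde m\ \text{ above the middle row},\qquad\Delta^2\le CN\widetilde m .
\end{equation}
Summing \eqref{eq:H} along the middle row, starting from $t_0$, and using Step 1, we get $\widetilde m\le C/N$. This proves (i).

\smallskip\noindent\emph{Step 3: the scaling limit.}
Consider a sequence with $N\to\infty$ and $\mm\to0$. The rectangles $\Gamma/N$ converge to a rectangle $\Omega$, and we may assume that $w/N\to w_\infty$. By Lemma \ref{lem:up} and \eqref{eq:low}, (R2) applies to $X$ and to $X^0$, with limits $f$ and $f_0$.

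The same two bounds show that the limits of $NH$ and $NH^0$ are nonnegative harmonic functions that vanish on $\partial\Omega\setminus\{w_\infty\}$. They are therefore multiples of $\operatorname{Im}\Phi$, where $\Phi$ maps $\Omega$ conformally onto the upper half-plane and sends $w_\infty$ to infinity. Hence $f=\lambda\sqrt{\Phi'}$ and $f_0=\lambda_0\sqrt{\Phi'}$ with $\lambda,\lambda_0$ real.

By linearity, along a further subsequence $N\widetilde H$ converges to $(\lambda-\lambda_0)^2\operatorname{Im}\Phi$ plus a constant. By \eqref{eq:tilde} this limit is bounded above near $w_\infty$, so $\lambda=\lambda_0$. Thus $N\widetilde X\to0$ locally uniformly in $\Omega$. Since $N\widetilde X$ is bounded on the whole middle row, summing \eqref{eq:H} now gives $N\widetilde m\to0$. Then (ii) follows from \eqref{eq:tilde}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slab}}

Fix $\zeta<\alpha/10$ and $0<\eta<\zeta/8$, and set $n=\lfloor\zeta N\rfloor$ and $\ell=\lfloor\eta N\rfloor$. Let $\mathcal G$ be the set of multiples of $n$ within distance $n$ of $S$. Let $h$ be the field $\go\ind_S$, set to zero on the gaps $[x-\ell,x+\ell]$, $x\in\mathcal G$. Constants written $C$ do not depend on $\zeta$ or $\eta$.

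\smallskip\noindent\emph{The gaps cost little.}
There are at most $C/\zeta$ gaps. Removing them one at a time, Lemma \ref{lem:mix} and \eqref{eq:Jb} give
\begin{equation}\label{eq:cost}
\|\pi_{\go\ind_S}-\pi_h\|_{TV}\le C\sqrt\eta/\zeta .
\end{equation}

\smallskip\noindent\emph{The magnetization is small.}
Uniformly in $w\in T$, we claim that
\begin{equation}\label{eq:mag}
N\la\gs_w\ra_h^2\le C,\qquad N\,\bbE\big[\la\gs_w\ra_h^2\big]\to0 .
\end{equation}
The first bound follows from Lemma \ref{lem:mix} and \eqref{eq:Jb}, since $\la\gs_w\ra_0=0$.

For the second, let $r=\lfloor\sqrt N\rfloor$ and $i\in S$. Condition $\gs_i$ successively on the spins of $i+\partial B_r$, on the middle row, and on $\gs_w$. The Markov property, \eqref{eq:osc} and \eqref{eq:Jb} give
\[
0\le\Cov_h(\gs_i,\gs_w)\le C\,I^i_r(h)\sqrt{r/N}\sqrt{1/N}=\frac CN\sqrt r\,I^i_r(h).
\]
Except for $O(r/\zeta)$ sites $i$, either $i$ is in a gap or $I^i_r(h)=I^i_r(\go)$. By symmetry $\la\gs_w\ra_h$ is centered. The Efron--Stein inequality and $(*)$ then yield
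\[
N\,\bbE\big[\la\gs_w\ra_h^2\big]\le C\,\bbE[\rho_r(\go)^2]+\frac{Cr}{\zeta N},
\]
which tends to zero by Proposition \ref{prop:resp}.

\smallskip\noindent\emph{The observable is small on the gaps.}
For $x\in\mathcal G$, the fields to the left and to the right of $x$ are supported on two sets at distance at least $\ell$. In zero field, the two exponential weights factorize up to a factor $C_\eta$, by Lemma \ref{lem:mix} and \eqref{eq:Ja}. Reversing the sign of the left part does not change the expectation of its weight. Hence $Z_{h^{(x)}}/Z_h\le C_\eta$.

Since $h^{(x)}$ has the same law as $h$, \eqref{eq:a} and \eqref{eq:mag} show that
\[
Y:=N\max_{x\in\mathcal G\cup\{0\}}a_x^2
\]
is bounded by a constant depending on $\eta$, and that $\bbE[Y]\to0$ uniformly in $w$.

\smallskip\noindent\emph{Conclusion.}
The boxes $x+B_n$, $x\in\mathcal G$, are at distance at least $M/2$ from $T$. By Lemma \ref{lem:up}, Lemma \ref{lem:gap} applies to them with $\delta=C/N^2$. If $i$ is not within $n/2$ of $\mathcal G$, then all the fields lie on one side of $i$, and $a_i^2=a_0^2$. Summing over $x\in\mathcal G$ gives
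\begin{equation}\label{eq:key}
\mm\le C\zeta+C(1+\zeta/\eta)\,Y .
\end{equation}
The first term does not depend on $\eta$, and this is what allows us to close the gaps at the end.

Let $\gep>0$. By \eqref{eq:key} and Lemma \ref{lem:crit}, we can choose $\zeta$ so small that, for every $\eta$,
\[
\limsup_{N\to\infty}\ \max_{w\in T}\bbE[\Delta^2]\le\gep^2 .
\]
Here part (ii) of the lemma is used when $Y$ is small, and part (i) on the complementary event, whose probability tends to zero. Lemma \ref{lem:pf}, \eqref{eq:mag} and \eqref{eq:cost} then give
\[
\limsup_{N\to\infty}\bbE\,\|\pi_{\go\ind_S}-\pi_0\|_{TV}\le\gep+C\sqrt\eta/\zeta .
\]
Let $\eta\to0$ and then $\gep\to0$. \qed

\subsection{Proof of Theorem \ref{th:main}}

Fix $\gep$ and take $\alpha<\min(\gep/2,1/4)$. In both measures, set to zero all the fields at distance less than $\alpha N$ from a corner. By Lemma \ref{lem:mix} and \eqref{eq:Jb}, this changes $d_{N,\gep}$ by at most a universal constant times $\sqrt{\alpha/\gep}$.

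We now remove the disorder from the sides in $\Sigma$ one at a time. By symmetry it suffices to treat the bottom side, which carries the field $h=\go\ind_S$. For large $N$, all the other fields sit at height at least $2M+1$.

Let $\pi'$ be the law of row $M+1$ in $\Lambda_N$, with these other fields but without $h$. It is obtained from $\mu_{\Gamma',0}$ by inserting a positive function of row $2M+1$. Let $\Psi=\pi_h/\pi_0$. Lemma \ref{lem:mix} and \eqref{eq:Ja} give $\pi'\le C\pi_0$ and $\Psi\ge1/C$, whatever the other fields are.

By the Markov property, adding $h$ multiplies the law of the rows at height at least $M+1$ by $\Psi/\pi'(\Psi)$. The resulting total variation distance is at most
\[
C\,\pi'(|\Psi-1|)\le C\|\pi_h-\pi_0\|_{TV}.
\]
Its expectation tends to zero by Proposition \ref{prop:slab}. These rows contain all the spins seen by $d_{N,\gep}$. Letting $N\to\infty$ and then $\alpha\to0$ completes the proof. \qed

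\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990).

\bibitem{BL} Q.~Berger and H.~Lacoin, \emph{Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift}, J. Inst. Math. Jussieu 17 (2018).

\bibitem{BN} Q.~Berger and S.~Nakajima, \emph{Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.

\bibitem{Ca} J.~Cardy, \emph{The Ising model in a random boundary field}, J. Phys. A 24 (1991).

\bibitem{Ch} S.~Chatterjee, \emph{On the decay of correlations in the random field Ising model}, Comm. Math. Phys. 362 (2018).

\bibitem{CCK} D.~Chelkak, D.~Cimasoni and A.~Kassel, \emph{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. Henri Poincar\'e D 4 (2017).

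\bibitem{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Correlations of primary fields in the critical Ising model}, arXiv:2103.10263.

\bibitem{CS} D.~Chelkak and S.~Smirnov, \emph{Universality in the 2D Ising model and conformal invariance of fermionic observables}, Invent. Math. 189 (2012).

\bibitem{DHV} B.~Derrida, V.~Hakim and J.~Vannimenus, \emph{Effect of disorder on two-dimensional wetting}, J. Stat. Phys. 66 (1992).

\bibitem{DHX} J.~Ding, F.~Huang and A.~Xia, \emph{A phase transition and critical phenomenon for the two-dimensional random field Ising model}, preprint (2023).

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).

\bibitem{DHN} H.~Duminil-Copin, C.~Hongler and P.~Nolin, \emph{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. 64 (2011).

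\bibitem{ENS} A.~van Enter, K.~Neto\v cn\'y and H.~Schaap, \emph{On the Ising model with random boundary condition}, J. Stat. Phys. 118 (2005).

\bibitem{GLT} G.~Giacomin, H.~Lacoin and F.~L.~Toninelli, \emph{Marginal relevance of disorder for pinning models}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{GBK} J.~Groeneveld, R.~J.~Boel and P.~W.~Kasteleyn, \emph{Correlation-function identities for general planar Ising systems}, Physica A 93 (1978).

\bibitem{Ha} A.~B.~Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C 7 (1974).

\bibitem{Iz} K.~Izyurov, \emph{Smirnov's observable for free boundary conditions, interfaces and crossing probabilities}, Comm. Math. Phys. 337 (2015).

\bibitem{KC} L.~P.~Kadanoff and H.~Ceva, \emph{Determination of an operator algebra for the two-dimensional Ising model}, Phys. Rev. B 3 (1971).

\bibitem{KR} S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. 10 (1980).

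\bibitem{L} H.~Lacoin, \emph{Hierarchical pinning model with site disorder: disorder is marginally relevant}, Probab. Theory Related Fields 148 (2010).

\bibitem{MW} B.~M.~McCoy and T.~T.~Wu, \emph{The Two-Dimensional Ising Model}, Harvard University Press (1973).

\bibitem{OA} OpenAI, \emph{Quenched $\mathrm{SLE}_3$ universality for the weak random-bond Ising model}, preprint (2026), github.com/openai/math.

\bibitem{PBTI} M.~Pleimling, F.~\'A.~Bagam\'ery, L.~Turban and F.~Igl\'oi, \emph{Logarithmic corrections in the two-dimensional Ising model in a random surface field}, J. Phys. A 37 (2004).

\bibitem{Sm} S.~Smirnov, \emph{Conformal invariance in random cluster models I}, Ann. of Math. 172 (2010).

\bibitem{St} J.~R.~Stembridge, \emph{Nonintersecting paths, Pfaffians, and plane partitions}, Adv. Math. 83 (1990).

\end{thebibliography}

\end{document}
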